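\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{clm}[equation]{Claim}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prp}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\varkappa}
\newcommand{\ph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\epi}[2]{\begin{flushright}\begin{tabular}{l}#1\\ \hfill\textit{#2}\end{tabular}\end{flushright}}

\begin{document}

\title[The Choquet--Deny problem for group actions]{The Choquet--Deny problem for group actions: which Schreier graphs are always Liouville?}
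\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the transitive actions of countable groups for which every non-degenerate random walk is Liouville. For a finitely generated amenable group, every infinite action of this kind has an infinite virtually abelian quotient. Nonetheless, already for three generators these actions form a non-Borel set.
\end{abstract}

\subjclass{60J50, 43A07, 20B07, 22D05, 03E15}
\keywords{random walk, Schreier graph, Liouville property, Choquet--Deny property, amenability.}

\maketitle

\section*{Introduction}

{\bf 1.} When a countable group $G$ acts on a set $X$, a probability measure $\mu$ on $G$ sets the points of $X$ in motion: at each step one applies an independent $\mu$-distributed group element. The measure is called \emph{Liouville on $X$} if all bounded harmonic functions of this Markov chain are constant. A given action may admit measures of both kinds, so there are two basic questions. Is \emph{some} non-degenerate measure Liouville? Is \emph{every} non-degenerate measure Liouville? If the answer to the second question is positive, one speaks of the \emph{Choquet--Deny property}.

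For the action of a group on itself both questions have been answered. Liouville measures exist precisely on amenable groups (V.~A.~Kaimanovich and A.~M.~Vershik \cite{KV}, J.~Rosenblatt \cite{Ros}). The Choquet--Deny problem was open much longer, until J.~Frisch, Y.~Hartman, O.~Tamuz and P.~Vahidi Ferdowsi \cite{FHTV} proved the converse of a theorem of W.~Jaworski \cite{Jaw04}. A group has this property if and only if none of its non-trivial quotients is ICC. For a finitely generated group this means virtual nilpotence. Moreover, it is enough to test symmetric measures of finite entropy.

\medskip

{\bf 2.} For general actions, that is, for Schreier graphs in place of Cayley graphs, the first question attracted attention in connection with Thompson's group. It was studied by Kaimanovich \cite{Kai17}, by K.~Juschenko and T.~Zheng \cite{JZ}, and by F.~M.~Schneider and A.~Thom \cite{ST}; see also the work of C.~R.~E.~Raja \cite{Raja} on continuous actions.

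The circle of ideas around the second question has developed in other directions: the structure of the boundary \cite{EK}, stopping times \cite{CF}, convex combinations \cite{FF}, group extensions \cite{Gou}, Lie groups \cite{BF}, and measured groupoids \cite{BCDKK}. The last of these papers concerns harmonic functions on the fibres of a groupoid, which for an action are copies of $G$ rather than of $X$. To our knowledge, the problem of describing the Choquet--Deny \emph{actions} has remained unresolved. It is the subject of the present paper.

The difficulty is that a Schreier graph need not have any symmetries. There is no action of $G$ on its harmonic functions, no entropy criterion, and no conjugacy classes to count.

\medskip

{\bf 3.} Our answer is combinatorial. Colour the points of $X$ in two colours. We call the colouring \emph{self-reproducing} if any finite set of points can be moved by a single group element so that each point lands arbitrarily deep inside its own colour. We prove (Theorem~\ref{thm:crit}) that \emph{a transitive action of a countable group is Choquet--Deny if and only if all its self-reproducing colourings are constant}. Failure of the property is always witnessed by a measure with full support and finite entropy. There is a parallel criterion for symmetric measures.

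For amenable groups this leads to an algebraic conclusion (Theorem~\ref{thm:amen}): \emph{every infinite Choquet--Deny action of a finitely generated amenable group has an infinite quotient on which the group acts through a virtually abelian group}. Thus such a group has an infinite Choquet--Deny action exactly when it virtually surjects onto $\ZZ$. In particular, if it is torsion or simple, then \emph{each} of its infinite Schreier graphs carries a non-Liouville symmetric walk of finite entropy. We do not know whether amenability can be dropped from this theorem.

\medskip

{\bf 4.} One might hope for an equivalent condition as simple as virtual nilpotence. There is none. \emph{The Choquet--Deny actions of the free group of rank three form a complete coanalytic set} (Theorem~\ref{thm:borel}), so the quantifier over colourings in our criterion cannot be traded for any Borel condition on the labelled Schreier graph. We also show that a Choquet--Deny Schreier graph may have exponential growth, that symmetric measures do not suffice to test the property, and that the property is not preserved by passing to an orbit in a product.

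\medskip

{\bf 5.} Section~\ref{sec:rw} contains the definitions and a martingale observation. The criterion is proved in Section~\ref{sec:col}. Amenable groups are treated in Section~\ref{sec:amen}, where the main step concerns automorphism groups of locally finite graphs. The examples and the complexity result occupy Section~\ref{sec:ex}. We end with a short comment on the name of the property.

\section{Group actions and Liouville property} \label{sec:rw}

\epi{C'est une sph\`ere infinie dont le centre\\ est partout, la circonf\'erence nulle part.}{B.~Pascal. Pens\'ees}

\subsection{}

Throughout, $G$ is a countable group, and a \textsf{$G$-space} is a set $X$ with a transitive right action of $G$. The stabilizer of a point $x$ is denoted by $G_x$. A \textsf{quotient} of $X$ is its image under an equivariant map.

A probability measure $\mu$ on $G$ is \textsf{non-degenerate} if its support generates $G$ as a semigroup, and \textsf{symmetric} if $\mu(g)=\mu(g^{-1})$ for all $g$. Its \textsf{entropy} is $-\sum_g\mu(g)\log\mu(g)$. Let $h_1,h_2,\dots$ be independent $\mu$-distributed \textsf{increments}, and put
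$$
g_0=e \;, \qquad g_t=h_1h_2\dots h_t \;.
$$
The sequence $(xg_t)$ is the \textsf{random walk on $X$} issued from $x$. A function $\ph$ on $X$ is \textsf{harmonic} if
$$
\ph(x)=\sum_g \mu(g)\ph(xg) \qquad\forall\,x\in X \;,
$$
and $\mu$ is \textsf{Liouville on $X$} if all bounded harmonic functions are constant.

We say that $X$ is \textsf{Choquet--Deny} if every non-degenerate measure is Liouville on $X$. It is \textsf{symmetrically Choquet--Deny} if this holds for every symmetric non-degenerate measure. Both properties pass to quotients, because harmonic functions can be lifted.

If $\ph$ is harmonic on $X$, then $g\mapsto\ph(xg)$ is harmonic on the image of $G$ in $\Sym(X)$. Virtually abelian groups are Choquet--Deny (see \cite{Jaw04}). Hence so is any $G$-space for which this image is virtually abelian.

\subsection{}

A \textsf{colouring} of $X$ is a point of the compact space $\{0,1\}^X$. A non-Liouville walk produces a random colouring when one applies the same increments to all starting points at once.

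\begin{clm} \label{clm:lim}
Let $\mu$ be non-degenerate and non-Liouville on $X$. Then there is a random colouring $\mathbf c$, measurable with respect to the increments, such that the function
$$
\psi(x)=\Pb\{\mathbf c(x)=1\}
$$
is non-constant, and almost surely
\begin{equation} \label{eq:lim}
\psi(xg_tf) \xrightarrow[t\to\infty]{} \mathbf c(x) \qquad\forall\,x\in X,\; f\in G \;.
\end{equation}
\end{clm}

\begin{proof}
Take a non-constant harmonic function $\ph$ with values in $[0,1]$. The martingale $\ph(xg_t)$ has a limit $\Phi_x$, and
$$
\ph(x)=\int_0^1 \Pb\{\Phi_x>\theta\}\,d\theta \;.
$$
Therefore, for some $\theta$ the integrand is not constant in $x$. Let $\mathbf c(x)$ be the indicator of the event $\{\Phi_x>\theta\}$. Since
$$
\Phi_x(h_1,h_2,\dots)=\Phi_{xg_t}(h_{t+1},h_{t+2},\dots) \;,
$$
the conditional expectation of $\mathbf c(x)$ given $h_1,\dots,h_t$ is $\psi(xg_t)$. Thus $\psi$ is harmonic, and \eqref{eq:lim} holds for $f=e$ by the martingale convergence theorem.

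An arbitrary $f$ has a positive weight $p$ with respect to some convolution power of $\mu$. By harmonicity,
$$
p\,\psi(zf)\le\psi(z) \;, \qquad p\,\bigl(1-\psi(zf)\bigr)\le 1-\psi(z) \qquad\forall\,z\in X \;.
$$
As the limit of $\psi(xg_t)$ is $0$ or $1$, the sequence $\psi(xg_tf)$ has the same limit.
\end{proof}

\section{Self-reproducing colourings} \label{sec:col}

\epi{Eadem mutata resurgo.}{Epitaph of Jacob Bernoulli}

\subsection{}

Let $K\subset X$ and $F\subset G$ be finite non-empty sets. An element $g\in G$ \textsf{reproduces} a colouring $c$ on $(K,F)$ if
\begin{equation} \label{eq:rep}
c(xgf)=c(x) \qquad\forall\,x\in K,\; f\in F \;.
\end{equation}
When $F$ is a ball in a finitely generated group, this says that the ball of the same radius around $xg$ in the Schreier graph has the colour of $x$.

The colouring $c$ is \textsf{self-reproducing} if such an element $g$ exists for every pair $(K,F)$. It is \textsf{symmetrically self-reproducing} if one can always choose $g$ so that both $g$ and $g^{-1}$ satisfy \eqref{eq:rep}.

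\begin{clm} \label{clm:tr}
Both classes of colourings are invariant under the translations $c\mapsto c(\,\cdot\,\ga)$, $\ga\in G$.
\end{clm}

\begin{proof}
If $g$ reproduces $c$ on $(K\ga,\ga^{-1}F\ga)$, then $\ga g\ga^{-1}$ reproduces the translate on $(K,F)$.
\end{proof}

\subsection{}

We first pass from measures to colourings. The point is that, by \eqref{eq:lim}, the colouring determined by one sample path can be read off along that path from an independent copy of the colouring.

\begin{lem} \label{lem:nec}
In the situation of Claim~\ref{clm:lim} the colouring $\mathbf c$ is almost surely self-reproducing. If $\mu$ is symmetric, then $\mathbf c$ is almost surely symmetrically self-reproducing.
\end{lem}

\begin{proof}
Denote by $\lambda$ the distribution of $\mathbf c$. Fix $(K,F)$ and a pattern $\pi\in\{0,1\}^K$ such that the event $B=\{\mathbf c|_K=\pi\}$ has positive probability. There are countably many such triples, and almost surely every finite pattern of $\mathbf c$ has positive probability. It is therefore enough to find the required element for $\lambda$-almost every $c$ with $c|_K=\pi$.

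Consider the non-random function
$$
d(g)=\sum_{x\in K}\sum_{f\in F} \bigl|\psi(xgf)-\pi(x)\bigr| \;, \qquad g\in G \;.
$$
Each summand equals $\lambda\{c: c(xgf)\ne\pi(x)\}$, so that
\begin{equation} \label{eq:d}
\lambda\bigl\{c:\ c|_K=\pi,\ \text{and $g$ does not reproduce $c$ on $(K,F)$}\bigr\}\le d(g) \;.
\end{equation}
By \eqref{eq:lim}, the sequence $d(g_t)$ almost surely converges. Its limit is $0$ on $B$ and at least $1$ outside $B$. In particular, $\inf_g d(g)=0$, and \eqref{eq:d} gives the first assertion.

Now let $\mu$ be symmetric, and let $0<\delta<1$. Put
$$
B_t=\{d(g_t)<\delta\} \;, \qquad
C_t=\{d(h_{2t}^{-1}\dots h_{t+1}^{-1})<\delta\} \;, \qquad
C'_t=\{d(g_{2t}^{-1})<\delta\} \;.
$$
We have $\Pb(B_t\triangle B)\to0$, whence $\Pb(B_t\triangle B_{2t})\to0$. The sequence $(h_{2t}^{-1},\dots,h_1^{-1})$ has the same distribution as $(h_1,\dots,h_{2t})$. Consequently,
$$
\Pb(C_t)=\Pb(B_t) \;, \qquad \Pb(C_t\triangle C'_t)=\Pb(B_t\triangle B_{2t}) \;.
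$$
The events $B_t$ and $C_t$ are independent, and therefore
$$
\Pb(B_{2t}\cap C'_t)\to\Pb(B)^2>0 \;.
$$
Thus some $g$ satisfies both $d(g)<\delta$ and $d(g^{-1})<\delta$. Since $\delta$ is arbitrary, the second assertion also follows from \eqref{eq:d}.
\end{proof}

\subsection{}

In the opposite direction we use heavy-tailed measures whose record increments are chosen in view of everything that can happen between the records. This device is due to Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV}, and it was systematized by A.~Erschler and Kaimanovich \cite{EK}. K.~Chawla and Frisch \cite[Section~2]{CF} used it to force the stabilization of lamps. Here it makes the colour stabilize.

\begin{lem} \label{lem:suf}
If $X$ has a non-constant self-reproducing colouring $c$, then some measure $\mu$ with full support and finite entropy is non-Liouville on $X$. If $c$ is symmetrically self-reproducing, then $\mu$ can be chosen symmetric.
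\end{lem}

\begin{proof}
Write $G=\{a_1,a_2,\dots\}$ and $X=\{x_1,x_2,\dots\}$. We choose elements $r_n\in G$ inductively. Given $r_1,\dots,r_{n-1}$, put
$$
F_n=\bigl(\{e\}\cup\{a_k^{\pm1},r_k^{\pm1}:k<n\}\bigr)^{n^2} \;, \qquad K_n=\{x_1,\dots,x_n\}F_n \;,
$$
and let $r_n$ reproduce $c$ on $(K_n,F_n)$. In the symmetric case we require the same of $r_n^{-1}$.

An increment is sampled as follows. One first picks its \textsf{level} $N\ge1$ with the distribution $\Pb\{N\ge n\}=1/n$. Given that $N=n$, the increment is \textsf{ordinary} with probability $2^{-n}$, and \textsf{special} otherwise. An ordinary increment is $a_n^{\pm1}$, with equiprobable signs. A special one is $r_n$, or, in the symmetric case, $r_n^{\pm1}$ with equiprobable signs. The resulting measure $\mu$ has full support. Its entropy exceeds that of $N$ by at most $\log4$, so it is finite.

Let $\tau_n$ be the time of the first increment of level at least $n$. The integer intervals $[\tau_n,\tau_{n+1})$, some of which are empty, partition the set of positive times. Call $n$ \textsf{good} if
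\begin{itemize}
\item[(i)] $\tau_{n+1}\le n^2$;
\item[(ii)] at most one increment of level $n$ occurs before time $\tau_{n+1}$;
\item[(iii)] the first increment of level $n$ is special.
\end{itemize}
Condition (i) fails with probability at most $\bigl(1-\frac1{n+1}\bigr)^{n^2-1}\le e^{1-n}$. Condition (ii) fails exactly when the first two increments of level at least $n$ both have level $n$. Hence $n$ is bad with probability at most
$$
\delta_n=e^{1-n}+(n+1)^{-2}+2^{-n} \;.
$$
By the Borel--Cantelli lemma, almost surely all large $n$ are good.

Suppose that $n\ge i$ is good and $\tau_n\le t<\tau_{n+1}$. Then $g_t=g_{\tau_n-1}\,r f$, where $g_{\tau_n-1}$ and $f$ belong to $F_n$, and $r$ is a special increment of level $n$. Since $x_ig_{\tau_n-1}\in K_n$, we obtain
\begin{equation} \label{eq:stab}
c(x_ig_t)=c(x_ig_{\tau_n-1}) \;.
\end{equation}
Thus the colour $c(xg_t)$ almost surely stabilizes for every $x$. By the Markov property, the function
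$$
\ph(x)=\Pb\bigl\{\lim_t c(xg_t)=1\bigr\}
$$
is harmonic.

It remains to see that $\ph$ is non-constant. Let $n\ge i$, and condition on the first increment being special, of level $n$, and equal to $r_n$. Then $\tau_n=1$. The conditional probability that $n$ is bad is at most $e^{1-n}+(n+1)^{-1}$, and the conditional probability that a given $k>n$ is bad is at most $\delta_k$. If all $k\ge n$ are good, then by \eqref{eq:stab} the colour of $x_ig_t$ never changes. Consequently,
$$
|\ph(x_ir_n)-c(x_i)|\le\frac1{n+1}+\sum_{k\ge n}\delta_k \xrightarrow[n\to\infty]{} 0 \;.
$$
As $c$ takes both values, $\ph$ is non-constant.
\end{proof}

\subsection{}

We can now state the criterion.

\begin{thm} \label{thm:crit}
For a transitive action of a countable group on a set $X$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] $X$ is Choquet--Deny;
\item[(ii)] every measure with full support and finite entropy is Liouville on $X$;
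\item[(iii)] every self-reproducing colouring of $X$ is constant.
\end{itemize}
They remain equivalent if one only considers symmetric measures in {\rm(i)} and {\rm(ii)}, and symmetrically self-reproducing colourings in {\rm(iii)}.
\end{thm}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is obvious, and (ii)$\Rightarrow$(iii) is Lemma~\ref{lem:suf}. The colouring in Claim~\ref{clm:lim} is non-constant with positive probability, because $\psi$ is non-constant. Hence Lemma~\ref{lem:nec} gives (iii)$\Rightarrow$(i).
\end{proof}

\section{Actions of amenable groups} \label{sec:amen}

\epi{Let me confess that we two must be twain\dots}{W.~Shakespeare. Sonnet 36}

\subsection{}

In this section $G$ is amenable. We fix a mean $m$ on $G$ that is invariant under left translations, right translations and inversion. One obtains such a mean by averaging a two-sided invariant mean with its reflection. For $f\in G$ and $x,y\in X$ put
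\begin{equation} \label{eq:ka}
\ka_f(x,y)=m\{g: xgf=yg\}=m\{g: x\cdot gfg^{-1}=y\} \;.
\end{equation}
This is the frequency with which the translates of $x$ and $y$ are joined by an $f$-edge.

\begin{clm} \label{clm:comm}
If $\ka_f(x,y)>0$, then the stabilizers $G_x$ and $G_y$ are commensurable, i.e., their intersection has finite index in each of them.
\end{clm}

\begin{proof}
By left invariance, $\ka_f(x\ga,y\ga)=\ka_f(x,y)$ for all $\ga\in G$. For a fixed $x$ the sets in \eqref{eq:ka} are pairwise disjoint, so that $\sum_z\ka_f(x,z)\le1$. Hence the orbit $yG_x$ is finite. In the same way $\sum_z\ka_f(z,y)\le1$, and the orbit $xG_y$ is finite.
\end{proof}

The next lemma is a counterpart for actions of the construction of switching elements in \cite{FHTV}.

\begin{lem} \label{lem:sep}
Suppose that $X$ is infinite and that $\ka_f(x,y)=0$ for all $f\in G$ and all $x\ne y$. Then $X$ is not symmetrically Choquet--Deny.
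\end{lem}

\begin{proof}
We claim that the following sets, and therefore also their inverses, are $m$-null:
$$
\text{(a) } \{g:xgf=yg\},\ x\ne y \;; \qquad
\text{(b) } \{g:xg=y\} \;; \qquad
\text{(c) } \{g:xgf=yg^{-1}\} \;.
$$
In (b) and (c) the points $x,y$ are arbitrary.

For (a) this is the hypothesis. Choose elements $\ga_1,\ga_2,\dots$ such that the points $z_i=x\ga_i^{-1}$ are distinct. The left translates of the set (b) by the $\ga_i$ are pairwise disjoint, so it is null. The left translate of the set (c) by $\ga_i$ is
$$
\{g: z_igf\ga_i^{-1}=yg^{-1}\} \;.
$$
On the intersection of two such translates one has $z_ig\cdot f\ga_i^{-1}\ga_jf^{-1}=z_jg$. This intersection is thus contained in a set of type (a). The set (c) has infinitely many translates with pairwise null intersections, so it is null as well.

Since finitely many null sets cannot cover $G$, for any pair $(K,F)$ there is an element $g$ such that the $2|K|+1$ sets
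\begin{equation} \label{eq:disj}
K \;, \qquad xgF \quad (x\in K) \;, \qquad xg^{-1}F \quad (x\in K)
\end{equation}
are pairwise disjoint.

Let $W(K,F)$ be the set of colourings that are reproduced on $(K,F)$ by some element together with its inverse. It is open. It is also dense. Indeed, given a pattern on a finite set $K'\supset K$, apply \eqref{eq:disj} to $(K',F)$ and paint the sets $xg^{\pm1}F$ in the colour of $x$. By the Baire theorem, symmetrically self-reproducing colourings are dense in $\{0,1\}^X$. Some of them are non-constant, and Theorem~\ref{thm:crit} applies.
\end{proof}

\begin{rem}
If $X=G$, then the set in \eqref{eq:ka} is either empty or a coset of the centralizer of $f$. So the hypothesis of the lemma holds when $G$ is ICC, and in this case the conclusion is the main result of \cite{FHTV}.
\end{rem}

\subsection{}

When some frequency \eqref{eq:ka} is positive, we will be led to a locally compact group with a conjugation invariant probability measure. Such a measure replaces a finite conjugacy class.

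Recall that the automorphism group of a connected locally finite graph is locally compact and second countable in the topology of pointwise convergence, and that vertex stabilizers are compact and open. Its closed subgroups with finitely many orbits are compactly generated. A locally compact group is \textsf{locally elliptic} if each of its compact subsets is contained in a compact subgroup. By a theorem of V.~P.~Platonov \cite{Pla} (see \cite[Section~4.D]{CH}), every locally compact group has a largest closed normal locally elliptic subgroup, its \textsf{locally elliptic radical}.

\begin{clm} \label{clm:ell}
Let $A$ be a locally compact group with a compact open subgroup $V$. Suppose that $A$ has a dense subgroup $A_0$ whose finitely generated subgroups are relatively compact. Then $A$ is locally elliptic.
\end{clm}

\begin{proof}
Let $C\subset A$ be compact and symmetric. By density and compactness, $VCV=SV$ for a finite set $S\subset A_0$. This set is symmetric, and $VSV=SV$. Therefore the subgroup it generates is $\bigcup_n S^nV\subset\langle S\rangle V$, which is relatively compact.
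\end{proof}

The following lemma is the key step. It is in the spirit of V.~I.~Trofimov's work on bounded automorphisms of graphs \cite{Tro} and of the study of just-non-compact groups by P.-E.~Caprace and N.~Monod \cite{CM}. The relevance to the Choquet--Deny property of conjugates that tend to the identity is known from the work of Jaworski and Raja \cite{JR}.

\begin{lem} \label{lem:key}
Let $L$ be a closed transitive group of automorphisms of an infinite connected locally finite graph $Y$. Suppose that every non-trivial normal subgroup of $L$ has finitely many orbits on $Y$. If $L$ carries a conjugation invariant probability measure $\nu\ne\delta_e$, then $L$ is discrete and virtually abelian.
\end{lem}

\begin{proof}
Let $N$ be the closed subgroup generated by $\supp\nu$. It is normal and non-trivial, so it has finitely many orbits. We first show that
\begin{equation} \label{eq:distal}
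\text{if $\ga,l_n\in L$ and $l_n\ga l_n^{-1}\to e$, then $\ga=e$.}
\end{equation}

Let $f_1,f_2,\dots$ be independent $\nu$-distributed elements. Almost surely they form a dense subset of $\supp\nu$, and hence generate a dense subgroup $\Lambda$ of $N$. For each $r$ the distribution of the tuple
$$
(l_nf_1l_n^{-1},\dots,l_nf_rl_n^{-1})
$$
is $\nu^{\otimes r}$, whatever $n$ is. By Fatou's lemma, for a compact set $C\subset L$ this tuple lies in $C^r$ for infinitely many $n$ with probability at least $\nu(C)^r$. Letting $C$ grow, we see that almost surely, for every $r$, the tuple stays in a compact set along some subsequence. Fix a realization $(f_i)$ with these properties.

Take finitely many elements $k\in\Lambda$. They are words in $f_1,\dots,f_r$ for some $r$. Along the corresponding subsequence their conjugates $l_nkl_n^{-1}$ stay in a compact set, and therefore
$$
l_n(k^{-1}\ga k)l_n^{-1}=(l_nkl_n^{-1})^{-1}\,(l_n\ga l_n^{-1})\,(l_nkl_n^{-1})\to e \;.
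$$
It follows that these finitely many elements $k^{-1}\ga k$ fix a common vertex. By Claim~\ref{clm:ell}, the closed subgroup $A$ generated by all $k^{-1}\ga k$, $k\in\Lambda$, is locally elliptic. It is normalized by $\Lambda$, hence by $N$. So $A\cap N$ is contained in the locally elliptic radical $R$ of $N$.

The radical $R$ is normal in $L$. If it were non-trivial, it would have finitely many orbits. It would then be compactly generated, hence compact, and $Y$ would be finite. Thus $A\cap N=\{e\}$. For $k\in N$ the commutator $\ga^{-1}k^{-1}\ga k$ belongs to $A\cap N$, so $\ga$ centralizes $N$. Its conjugates $l_n\ga l_n^{-1}$ centralize $N$ as well. For large $n$ they fix a point in each of the finitely many $N$-orbits, and therefore they fix all of $Y$. This proves \eqref{eq:distal}.

Next we show that the stabilizer of a vertex $x$ is finite. Otherwise, for each $n$ some non-trivial $u\in L$ fixes the ball $B(x,n)$ pointwise. Among the vertices moved by $u$, let $v$ be one nearest to $x$. For $1\le j\le n$, the element $u$ fixes pointwise the ball of radius $j-1$ around the vertex at distance $j$ from $v$ on a geodesic from $v$ to $x$. Conjugating so that $v$ becomes $x$, we obtain elements $u_n$ and vertices $z_{n,j}$ with the following properties: $u_n$ moves $x$, the vertex $z_{n,j}$ is at distance $j$ from $x$, and $u_n$ fixes $B(z_{n,j},j-1)$ pointwise.

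Each $u_n$ fixes a neighbour of $x$, so the sequence $(u_n)$ is relatively compact. By local finiteness, a subsequence converges to an element $\ga$ that moves $x$ and fixes balls $B(z_j,j-1)$ pointwise for all $j$. If $xl_j=z_j$, then $l_j\ga l_j^{-1}\to e$, which contradicts \eqref{eq:distal}.

Thus $L$ is discrete, and $N$ is a finitely generated subgroup of finite index. It is generated by finitely many atoms of $\nu$. Each atom has a finite conjugacy class, so the centre of $N$ has finite index in $L$.
\end{proof}

\subsection{}

Call an infinite $G$-space \textsf{just infinite} if every subgroup properly containing a point stabilizer has finite index in $G$.

\begin{thm} \label{thm:amen}
Let $G$ be a finitely generated amenable group.
\begin{itemize}
\item[(i)] For a just infinite $G$-space $X$ exactly one of the following holds: the image of $G$ in $\Sym(X)$ is virtually abelian, or some symmetric measure with full support and finite entropy is non-Liouville on $X$.
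\item[(ii)] Every infinite symmetrically Choquet--Deny $G$-space has an infinite quotient on which $G$ acts through a virtually abelian group.
\end{itemize}
\end{thm}

\begin{proof}
(i) We saw in Section~\ref{sec:rw} that the two possibilities exclude each other. Suppose that the second one fails. By Theorem~\ref{thm:crit} and Lemma~\ref{lem:sep}, we have $\ka_f(x,y)>0$ for some $f$ and some $x\ne y$.

Commensurability of stabilizers is a $G$-invariant equivalence relation on $X$. Let $Y$ be the class of $x$, and let $G_0$ be its setwise stabilizer. The group $G_0$ is transitive on $Y$. By Claim~\ref{clm:comm}, $y\in Y$, so $G_0$ properly contains $G_x$. Hence $G_0$ has finite index in $G$. In particular, it has a finite symmetric generating set $S$, the set $Y$ is infinite, and there are finitely many classes.

Join $xg$ to $xag$ for all $g\in G_0$ and $a\in S$, discarding loops. This makes $Y$ a connected graph on which $G_0$ acts by automorphisms. The neighbours of $x$ lie in the set $xSG_x$, which is finite by commensurability. Let $L$ be the closure of the image of $G_0$ in the automorphism group of this graph.

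The orbits of a non-trivial normal subgroup of $L$ form a $G_0$-invariant partition of $Y$ whose blocks are not singletons. The stabilizer in $G_0$ of the block of $x$ properly contains $G_x$. It therefore has finite index, and there are finitely many orbits.

For a compactly supported continuous function $\ph$ on $L$, let $\widetilde\ph$ be its lift to $G_0$, extended by zero to $G$. The positive functional
$$
\ph\mapsto m\bigl(g\mapsto\widetilde\ph(gfg^{-1})\bigr)
$$
defines a finite Radon measure $\nu$ on $L$. Since $m$ is left invariant, $\nu$ is invariant under conjugation by $G_0$, and by continuity under conjugation by $L$. Any element of $G$ that sends $x$ to $y$ belongs to $G_0$. Hence the compact open set $\{l\in L:xl=y\}$, which does not contain the identity, has measure $\ka_f(x,y)>0$.

After normalizing $\nu$ we can apply Lemma~\ref{lem:key}, so $L$ is virtually abelian. The subgroup of $G$ that preserves all the equivalence classes has finite index, and its image in $\Sym(X)$ embeds in a finite power of $L$. This proves (i).

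(ii) Finite index subgroups of $G$ are finitely generated, so the union of a chain of infinite index subgroups has infinite index. By Zorn's lemma, every infinite $G$-space has a just infinite quotient. It remains to apply (i) to this quotient.
\end{proof}

\begin{cor}
For a finitely generated amenable group $G$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] there is an infinite Choquet--Deny $G$-space;
\item[(ii)] there is an infinite symmetrically Choquet--Deny $G$-space;
\item[(iii)] a finite index subgroup of $G$ surjects onto $\ZZ$.
\end{itemize}
\end{cor}

\begin{proof}
Condition (iii) is equivalent to $G$ having an infinite virtually abelian quotient group. Such a group is a Choquet--Deny $G$-space, so (iii)$\Rightarrow$(i)$\Rightarrow$(ii). Theorem~\ref{thm:amen} gives (ii)$\Rightarrow$(iii).
\end{proof}

\begin{rem}
It would be interesting to know whether Theorem~\ref{thm:amen} holds for all finitely generated groups. The question is not vacuous, since a non-amenable group may have faithful amenable actions. Our proof uses an invariant mean on $G$ itself, and not merely on $X$.
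\end{rem}

\section{Lamps, trees, and complexity} \label{sec:ex}

\epi{For we are very lucky, with a lamp before the door\dots}{R.~L.~Stevenson. The Lamplighter}

\subsection{}

All our examples live on sets
$$
X=\ZZ\times D \;, \qquad D=\bigoplus_{i\in I}\ZZ_2 \;,
$$
where $I$ is at most countable. We denote the standard basis of $D$ by $(\eps_i)$, and call $\{n\}\times D$ the \textsf{fibre} over $n$. Fix a sequence $(w_n)_{n\in\ZZ}$ in $\{0\}\cup\{\eps_i:i\in I\}$ in which each $\eps_i$ occurs with bounded gaps. For infinite $I$ one can let $w_n$ be the $j$-th basis vector when $2^j$ is the largest power of $2$ dividing $n$, and put $w_0=0$. Define
\begin{equation} \label{eq:sa}
(n,v)s=(n+1,v) \;, \qquad (n,v)a=(n,v+w_n) \;.
\end{equation}
Since $(n,v)s^kas^{-k}=(n,v+w_{n+k})$, for each $i$ there is a finite set $E_i\subset\langle s,a\rangle$ such that
\begin{equation} \label{eq:Ei}
x+\eps_i\in xE_i \qquad\forall\,x\in X \;,
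\end{equation}
where the addition takes place in the fibre. In particular, $\langle s,a\rangle$ is transitive.

Given a strict partial order $\prec$ on $I$, call a linear map of $D$ \textsf{unitriangular} if it sends each $\eps_i$ to $\eps_i$ plus a sum of vectors $\eps_j$ with $j\prec i$.

\begin{clm} \label{clm:uni}
Let $\prec$ be well-founded. Let $G\subset\Sym(X)$ be generated by $s$, $a$, and any family of involutions that preserve each fibre and act on it by an affine map with unitriangular linear part. Then $X$ is Choquet--Deny.
\end{clm}

\begin{proof}
Every element of $G$ shifts the first coordinate by a constant, and maps fibres to fibres by affine maps with unitriangular linear parts. Let $c$ be self-reproducing. We show by induction along $\prec$ that $c$ is invariant under addition of $\eps_i$. Given $x$, let $g$ reproduce $c$ on $(\{x,x+\eps_i\},E_i\cup\{e\})$. Then
$$
c(x+\eps_i)=c\bigl((x+\eps_i)g\bigr)=c(xg+\eps_i)=c(x) \;.
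$$
The second equality follows from the inductive hypothesis, and the third from \eqref{eq:Ei}. Thus $c$ is constant on fibres.

Now let $g$ reproduce $c$ on $(\{x,xs\},\{e,s\})$. The points $xsg$ and $xgs$ lie in the same fibre, so
$$
c(xs)=c(xsg)=c(xgs)=c(x) \;.
$$
Hence $c$ is constant, and Theorem~\ref{thm:crit} applies.
\end{proof}

\subsection{}

Three features of Choquet--Deny groups are lost on passing to actions.

\begin{prp} \label{prp:ex}
Each of the following occurs for some three-generated metabelian group $G$:
\begin{itemize}
\item[(i)] a Choquet--Deny $G$-space whose Schreier graph has exponential growth;
\item[(ii)] a Choquet--Deny $G$-space $X$ such that some orbit in $X\times X$ is not even symmetrically Choquet--Deny;
\item[(iii)] a symmetrically Choquet--Deny $G$-space that is not Choquet--Deny.
\end{itemize}
\end{prp}

\begin{proof}
In each case $G=\langle s,a,b\rangle$, where $a$ and $b$ act by translations in the fibres. Such a group is metabelian.

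(i) Take $I=\ZZ$, the generators \eqref{eq:sa}, and $(n,v)b=(n,v+\eps_n)$. Claim~\ref{clm:uni} applies with the empty order. On the other hand, the edges labelled $s$ and $b$ already form the Cayley graph of the lamplighter group.

(ii) Take $D=\ZZ_2$ and $w_n\equiv1$. Let $b$ interchange the two points of the fibre over $0$ and fix all other points. Again $X$ is Choquet--Deny by Claim~\ref{clm:uni}. The pairs $\bigl((n,v),(n+1,v')\bigr)$ form a single orbit. Colour such a pair by $v+v'$. This colour is preserved by $s$ and $a$, and also by $b$ unless $n\in\{-1,0\}$. Hence it is reproduced on any given $(K,F)$ by both $s^k$ and $s^{-k}$ for large $k$.

(iii) Take $I=\{1,2\}$. This time, instead of \eqref{eq:sa}, let $a$ add $\eps_1$ in the fibres over $n\ge0$, and let $b$ add $\eps_2$ in the fibres over $n<0$. Both act trivially elsewhere. The colouring by the second coordinate of $v$ is reproduced on any $(K,F)$ by a large positive power of $s$. So $X$ is not Choquet--Deny.

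Now let $c$ be symmetrically self-reproducing, and let $x$ lie over some $n\ge0$. Of two mutually inverse elements reproducing $c$ on $(\{x,x+\eps_1\},\{e,a\})$, one has a non-negative shift. Call it $g$. Then
$$
(x+\eps_1)g=xg+\eps_1=xga \;,
$$
whence $c(x+\eps_1)=c(x)$. By Claim~\ref{clm:tr}, we may apply this to the translates of $c$ by powers of $s$, so it holds for all $x$. Using $b$ and the element with non-positive shift, we obtain invariance under addition of $\eps_2$ in the same way. Thus $c$ is constant on fibres. As at the end of the proof of Claim~\ref{clm:uni}, it is constant.
\end{proof}

\begin{rem}
The device in (ii), passing to the difference of two configurations that move with a common shift, is taken from Kaimanovich \cite{Kai24}. There it produces a non-Liouville measure with Liouville marginals on a product of groups, which is only possible with infinite entropy. For actions, by Theorem~\ref{thm:crit}, finite entropy suffices.
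\end{rem}

\subsection{}

The actions of the free group of rank three on a countably infinite set $X$ form the Polish space $\Sym(X)^3$. Recall that a \textsf{tree} is a set of finite sequences of positive integers that is closed under taking initial segments. The trees without infinite branches form a complete coanalytic subset of the compact space of all trees \cite[27.1]{Kec}.

\begin{thm} \label{thm:borel}
The transitive Choquet--Deny actions of the free group of rank three form a complete coanalytic subset of $\Sym(X)^3$. In particular, this set is not Borel.
\end{thm}

\begin{proof}
Transitivity is a Borel condition. So is the condition on a pair, consisting of an action and a colouring, that the colouring be non-constant and self-reproducing. By Theorem~\ref{thm:crit}, the set in question is coanalytic. We will assign to each tree $\Tc$, continuously, a transitive action that is Choquet--Deny if and only if $\Tc$ has no infinite branch.

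Let $I$ be the set of all finite sequences of positive integers, and let $s,a$ be as in \eqref{eq:sa}. List the pairs $(\rho,\si)\in I^2$ in which $\si$ properly extends $\rho$ as a sequence $(\rho_j,\si_j)_{j\ge1}$, each pair appearing infinitely often. Define an involution $b$ by
$$
(2^j,v)\,b=\bigl(2^j,\ v+v(\rho_j)\,\eps_{\si_j}\bigr) \qquad\text{if } \si_j\in\Tc \;,
$$
and let $b$ fix all other points. The triple $(s,a,b)$ depends continuously on $\Tc$.

Write $\si\prec\rho$ if $\si\in\Tc$ and $\si$ properly extends $\rho$. If $\Tc$ has no infinite branch, then this order is well-founded, and the action is Choquet--Deny by Claim~\ref{clm:uni}.

Suppose now that $\Tc$ has an infinite branch, and let $\mathcal B\subset\Tc$ be the set of its finite initial segments. We construct a self-reproducing colouring of the form
\begin{equation} \label{eq:beta}
c(n,v)=v\bigl(\beta(n)\bigr) \;, \qquad \beta:\ZZ\to\mathcal B \;.
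\end{equation}
Any such colouring is non-constant. We treat the countably many pairs $(K,F)$ one after another, and at each stage $\beta$ has been defined on a finite set.

Given $(K,F)$, extend $\beta$ arbitrarily to an interval $[-R,R]$ that contains its current domain and the projection of $K$. Let $r$ bound the word lengths of the elements of $F$. Choose $k$ so that the interval
$$
J=[k-R-r,\ k+R+r]
$$
is disjoint from $[-R,R]$ and contains no power of $2$. Then choose $\si\in\mathcal B$ so long that
\begin{itemize}
\item[(i)] $\si$ properly extends $\beta(n)$ for all $|n|\le R$;
\item[(ii)] $v(\si)=0$ for all $(n,v)\in K$;
\item[(iii)] $w_n\ne\eps_\si$ for all $n\in J$.
\end{itemize}
Put $\beta\equiv\si$ on $J$.

For each $|n|\le R$ there are arbitrarily large $j$ with $(\rho_j,\si_j)=(\beta(n),\si)$. For a sufficiently large such $j$, the element $s^{2^j-n}\,b\,s^{n-2^j}$ adds $v(\beta(n))\,\eps_\si$ to $v$ in the fibre over $n$, and acts trivially on the other fibres over $[-R,R]$. Let $g$ be the product of these $2R+1$ elements, followed by $s^k$. Then
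$$
(n,v)\,g=\bigl(n+k,\ v+c(n,v)\,\eps_\si\bigr) \qquad\forall\,(n,v)\in K \;.
$$
By (ii), the $\si$-coordinate of this point is $c(n,v)$. A path of length at most $r$ issued from it stays over $J$. There $b$ acts trivially and, by (iii), $a$ does not change the $\si$-coordinate. Since over $J$ the colour is the $\si$-coordinate, $g$ reproduces \eqref{eq:beta} on $(K,F)$, however $\beta$ is extended later.

In the limit $\beta$ is defined on all of $\ZZ$, and $c$ is self-reproducing. By Theorem~\ref{thm:crit}, the action is not Choquet--Deny.
\end{proof}

\section{Appendix. ``The Choquet--Deny theorem''}

\epi{Nihil sub sole novum.}{Ecclesiastes}

The name goes back to a 1960 note of G.~Choquet and J.~Deny \cite{CD} on the convolution equation $\mu=\mu*\si$ on locally compact abelian groups. For the integer lattice the constancy of bounded harmonic functions had been obtained five years earlier by D.~Blackwell \cite{Bla}, and the first step beyond commutativity was made by E.~B.~Dynkin and M.~B.~Malyutov \cite{DM}.

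Blackwell's paper is devoted to general countable Markov chains. He describes their bounded harmonic functions in terms of \emph{almost closed sets}, which a sample path eventually either never leaves or never visits. The two colour classes in Lemma~\ref{lem:suf} are sets of this kind. From this point of view, Theorem~\ref{thm:crit} says that the existence of a non-trivial decomposition into almost closed sets, for some non-degenerate walk, can be recognized without mentioning any walk. For an abelian group acting on itself, the absence of non-constant self-reproducing colourings comes down to the equality $xfg=xgf$.

\end{document}
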